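\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\cP}{\mathcal P}
\newcommand{\hh}{\mathfrak h}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}

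\title[The Dry Ten Martini Problem for Type I operators]{Normal forms, monotonicity of gap heights and the Dry Ten Martini Problem for all Type I operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every irrational frequency and every analytic potential, we show that a Type I spectral energy satisfying the gap-labelling condition bounds an open gap. This was known for subcritical and supercritical energies. The critical case is new, and it completes the proof of the conjecture of Ge--Jitomirskaya--You. In particular, all gaps of the critical almost Mathieu operator stay open under small analytic perturbations.

One argument covers the three regimes, and it uses neither almost reducibility nor the dual long-range operator. By gluing a vector bundle on the Riemann sphere, we conjugate a Type I cocycle, after an arbitrarily small change of frequency, to a cocycle with a single harmonic. Among such cocycles the Lyapunov exponent obeys a maximum principle, which forces the height of a gap to decrease with its label.
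\end{abstract}

\maketitle

\section{Introduction}

\subsection{Hall conductance and the robustness of gaps at criticality}

In the theory of Thouless, Kohmoto, Nightingale and den Nijs \cite{TKNN}, each spectral gap of a lattice electron in a magnetic field carries an integer, its Hall conductance. Topology tells us which integers may occur. Whether they do occur, and continue to do so when the model is perturbed, is a question of analysis.

We study the operators
\[
(H_{v,\alpha,x}u)_n=u_{n+1}+u_{n-1}+v(x+n\alpha)u_n
\]
on $\ell^2(\Z)$, where $\alpha\in\R\setminus\Q$, $x\in\T=\R/\Z$ and $v\in C^\omega(\T,\R)$. Write $\Sigma_{v,\alpha}$ for the spectrum and $N_{v,\alpha}$ for the integrated density of states. By the Gap Labelling Theorem \cite{JM}, on each bounded gap $N_{v,\alpha}\equiv k\alpha \pmod\Z$ for some integer $k\ne0$, the \emph{label}. We say that \emph{all gaps are open} if every $k\neq0$ is the label of a gap.

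The Dry Ten Martini Problem (DTMP) asks this for the almost Mathieu operator (AMO), $v(x)=2\lambda\cos2\pi x$. The isotropic square lattice corresponds to the critical coupling $\lambda=1$. Our first result is that the answer is robust at every coupling. Here $\|f\|_h$ is the supremum of $|f|$ on $|\Im x|<h$.

\begin{theorem}\label{thm:amo}
Let $\alpha\in\R\setminus\Q$, $\lambda>0$ and $h>\frac1{2\pi}\log^+(1/\lambda)$. There is $\delta_0>0$ such that all gaps of $H_{2\lambda\cos+f,\alpha,x}$ are open whenever $f$ is real analytic and $\|f\|_h<\delta_0$. In particular, for $\lambda=1$ every $h>0$ is allowed.
\end{theorem}

For $\lambda>1$ this is due to Li--Xu--Zhou \cite{LXZ}, and for $\lambda<1$ it follows from the work of Ge \cite{Ge} and Li \cite{Li}. The case $\lambda=1$ is new. It is not a consequence of the unperturbed statement, since one perturbation has to keep infinitely many gaps open.

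\subsection{From the almost Mathieu operator to the Type I conjecture}\leavevmode

\smallskip
\noindent\textbf{The almost Mathieu operator.}
Choi--Elliott--Yui \cite{CEY} opened all gaps for very Liouvillean frequencies, and Puig \cite{P} did so for Diophantine frequencies and small or large coupling. Avila--Jitomirskaya \cite{AJ} proved that the spectrum is always a Cantor set, and Avila--You--Zhou \cite{AYZ} solved the DTMP for $\lambda\ne1$. The critical case was settled recently by Borgnia--Faust \cite{BF}. Work of Avila--You--Zhou on that case, which we have not seen, is reported in \cite{GJY3}. Borgnia--Faust--Li \cite{BFL} treated the unitary almost Mathieu operator. The critical arguments in \cite{BF,BFL} continue a gap in the coupling constant of an explicit model.

\medskip
\noindent\textbf{Global theory and Type I energies.}
Let $L_y(E)$ be the Lyapunov exponent, on the line $\Im x=y$, of the cocycle
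\[
S_E^v(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},
\]
and let $L(E)=L_0(E)$. Avila \cite{Av} showed that $y\mapsto L_y(E)$ is even, convex and piecewise affine, with slopes in $2\pi\Z$. A spectral energy is \emph{supercritical} if $L(E)>0$, \emph{subcritical} if $L_y(E)=0$ for all small $y$, and \emph{critical} otherwise.

Ge--Jitomirskaya--You \cite{GJY,GJY2} defined the $T$-acceleration $\overline\omega(E)$ as the first nonzero slope for $y>0$, divided by $2\pi$, or as $0$ if there is none. They call $E$ \emph{Type I} if $\overline\omega(E)=1$. Equivalently, $L_y(E)$ has slope $2\pi$ on some interval inside the strip of analyticity. An operator is of Type I if all its spectral energies are. They proved Cantor spectrum for such operators and proposed the following.

\begin{conjecture}[\cite{GJY,You}]\label{conj}
For a Type I operator, every label is carried by an open gap.
\end{conjecture}

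\noindent\textbf{Noncritical energies.}
Li--Xu--Zhou \cite{LXZ} proved the conjecture at supercritical energies, using the two-dimensional center of the Aubry dual \cite{GJYZ,GJ}. Ge \cite{Ge} and Li \cite{Li} proved it at subcritical energies. These proofs apply almost reducibility, either to the cocycle or to its dual center. At a critical energy neither is subcritical, and this case was left open; see \cite{Li}. We prove the conjecture in full.

\begin{theorem}\label{thm:main}
Let $\alpha\in\R\setminus\Q$ and $v\in C^\omega(\T,\R)$. Let $E_0\in\Sigma_{v,\alpha}$ be a Type I energy with $N_{v,\alpha}(E_0)\in\alpha\Z+\Z$. Then $E_0$ is an endpoint of an open spectral gap. Consequently, Conjecture~\ref{conj} holds.
\end{theorem}

No other value of $\overline\omega$ would do. The potential $2\lambda\cos2\pi mx$ has $\overline\omega=m$ on its spectrum and misses all labels outside $m\Z$, while $v=0$ has $\overline\omega=0$ and no bounded gaps. Examples with collapsed gaps and fundamental period one are constructed in \cite{LWWZ}.

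The Schr\"odinger form plays no role in the proof. Call an analytic $\SL(2,\R)$ cocycle \emph{Type I} if $L_y$ has slope $2\pi$ on some interval, and let $\varrho$ be the projective rotation number (Section~\ref{sec:rot}).

\begin{theorem}\label{thm:cocycle}
Let $\alpha\in\R\setminus\Q$ and let $A\in C^\omega(\T,\SL(2,\R))$ be homotopic to a constant. If $(\alpha,A)$ is of Type I and $\varrho(\alpha,A)\in\alpha\Z+\Z$, then $A$ is a local maximum or a local minimum of $\varrho(\alpha,\cdot)$ on $C^0(\T,\SL(2,\R))$.
\end{theorem}

In the language of \cite{ABD}, the rotation number is locked or semi-locked.

\subsection{Two structural results}

The proof gives two further statements. The first explains why Type I operators resemble the AMO. Let $\beta(\alpha)=\limsup_{j\to\infty}-\frac1j\log\|j\alpha\|$, where $\|\cdot\|$ is the distance to $\Z$.

\begin{theorem}\label{thm:nf}
Let $\beta(\alpha)=0$ and let $(\alpha,A)$ be a Type I cocycle homotopic to a constant. Then $(\alpha,A)$ is conjugate to an $\SL(2,\R)$ cocycle of the form
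\[
\widehat P_{-1}e^{-2\pi ix}+\widehat P_0+\widehat P_1e^{2\pi ix}.
\]
The conjugacy is real, and is holomorphic on a strip extending beyond the first turning point of $L_y$.
\end{theorem}

The second concerns the AMO itself.

\begin{theorem}\label{thm:heights}
Let $\alpha\in\R\setminus\Q$ and $\lambda>0$. Let $\eta_k$ be the maximum of $L(E)$ on the gap of the AMO with label $k$. Then $\eta_{-k}=\eta_k$ and
\[
\eta_1>\eta_2>\eta_3>\cdots,\qquad \eta_k\to\log^+\lambda .
\]
\end{theorem}

\subsection{Methodology}

\subsubsection{Gluing}
On a line where $L_y$ has slope $2\pi$, the cocycle is uniformly hyperbolic. After solving one scalar cohomological equation it becomes $\diag(c/z,z/c)$, with $z=e^{2\pi ix}$. This expression makes sense down to $z=0$. We may therefore cap off the annulus with two discs and obtain a vector bundle on the sphere. In a frame of global sections, the cocycle is a Laurent polynomial. The device goes back to Birkhoff's treatment of $q$-difference equations \cite{Bi}; see \cite{DV} for the local theory when $|q|=1$.

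\subsubsection{A maximum principle}
Up to trivial symmetries, single-harmonic cocycles with a given coupling form a family $P_{\e,E}$, in which $\e=0$ is the AMO. We show that $L$ has no local maximum on the uniformly hyperbolic part of this family. A conjugacy of degree one matches $\e>0$ with $\e<0$ and shifts the label by one. The gaps with different labels thus line up in a single chain, along which the height is monotone. Hence an open gap with a large label forces all gaps with smaller labels to be open, for every $\e$.

The idea of opening gaps by excluding critical points of $L$ is due to Riedel \cite{Ri}. Borgnia--Faust \cite{BF} proved that gap heights are monotone in the coupling. Here the coupling is fixed and the label varies.

\subsubsection{Liouvillean frequencies}
When the cohomological equation cannot be solved, $\alpha$ is exponentially close to rationals $p/q$. We take the normal form at a nearby quadratic irrational, and show that the conjugacy has size $e^{o(q)}$ and degree $o(q)$. We also show that the gaps with label $o(q)$ at frequency $p/q$ have height at least $e^{-o(q)}$. Playing subexponential gaps against an exponential approximation is the scheme of \cite{AJ,AYZ}.

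Besides standard facts, we use two deep results: Theorem~\ref{thm:avila} below, and the Ten Martini theorem \cite{AJ}. From the latter we need only that the AMO has infinitely many gaps. None of \cite{AYZ,BF,Ge,Li,LXZ} is used.

\subsection{Organization of the paper}
Section~\ref{sec:pre} fixes notation. Single-harmonic cocycles are classified in Section~\ref{sec:model}, and the monotonicity of their gap heights is proved in Section~\ref{sec:mono}. Section~\ref{sec:rat} contains the estimates at rational frequencies, and Section~\ref{sec:nf} the normal form. The main theorems are deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:pre}

We write $z=e^{2\pi ix}$ and $f=\sum_j\widehat f_jz^j$. The supremum of $\|f\|$ on the line $\Im x=y$ is denoted by $|f|_y$. Fractions $p/q$ are in lowest terms.

\subsection{Cocycles and uniform hyperbolicity}
For $\alpha\in\R$ and $A\in C^0(\T,\SL(2,\C))$, let $A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$ and $A_{-n}(x)=A_n(x-n\alpha)^{-1}$. Put
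\[
L(\alpha,A)=\lim_{n\to\infty}\frac1n\int_\T\log\|A_n(x)\|\,dx,\qquad L_y(\alpha,A)=L(\alpha,A(\cdot+iy)).
\]
The cocycle is \emph{uniformly hyperbolic} (UH) if there is a continuous invariant splitting $E^u(x)\oplus E^s(x)$ into uniformly expanded and contracted lines. We use the following standard facts; see \cite{Av,AJS} and, for the last one, \cite{Fu}.
\begin{itemize}
\item[(F1)] A cocycle is UH if and only if some iterate maps a continuous cone field strictly into itself. This is an open condition on $(\alpha,A)$, and the splitting and $L$ are continuous on the UH set. If $A$ is holomorphic and UH on every line of an open strip, the splitting is holomorphic there.
\item[(F2)] $L$ is upper semicontinuous in $(\alpha,A)$. If $\alpha\notin\Q$ and $\eta>0$, there is $C$ such that $|A'_n|_0\le Ce^{n(L(\alpha,A)+\eta)}$ for all $n\ge0$ and all $(\alpha',A')$ near $(\alpha,A)$.
\end{itemize}

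\begin{theorem}[{\cite[Theorems 5 and 6]{Av}}]\label{thm:avila}
Let $\alpha\notin\Q$ and let $A$ be holomorphic on a strip, with values in $\SL(2,\C)$. Then $y\mapsto L_y(\alpha,A)$ is convex and piecewise affine, with slopes in $2\pi\Z$. If $L_{y_0}>0$, then $(\alpha,A(\cdot+iy_0))$ is UH if and only if $L_y$ is affine near $y_0$.
\end{theorem}

\subsection{Winding and rotation numbers}\label{sec:rot}
From now on cocycles take values in $\SL(2,\R)$ on the real axis and are homotopic to a constant. In particular $L_y$ is even. We identify $\R\mathbb P^1$ with $\R/\Z$ by sending the line of angle $\pi\theta$ to $\theta$.

A \emph{conjugacy} is a continuous map $B:\R\to\SL(2,\R)$ with $B(x+1)=\pm B(x)$. It conjugates $(\alpha,A)$ to $(\alpha,B(\cdot+\alpha)^{-1}AB)$. Its degree $\deg B$ is that of the map $x\mapsto\R B(x)e_1$ from $\T$ to $\R\mathbb P^1$.

If $(\alpha,A)$ is UH, let $\wind(\alpha,A)$ be the degree of $E^u:\T\to\R\mathbb P^1$. It is locally constant, and conjugation by $B$ lowers it by $\deg B$.

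The projective action of $A$ has a lift $\widetilde A_x:\R\to\R$ that is continuous in $x\in\T$. The rotation number is
\[
\varrho=\lim_{n\to\infty}\frac1n\bigl(\widetilde A_{x+(n-1)\alpha}\circ\dots\circ\widetilde A_x(\theta)-\theta\bigr).
\]
It is independent of $\theta$, and also of $x$ if $\alpha\notin\Q$ \cite{He,JM}. It is nondecreasing in $\widetilde A$, and changing the lift changes it by an integer. For nearby cocycles we always take nearby lifts. Following the orbit of $E^u$, we get
\begin{equation}\label{eq:rho}
\varrho\equiv\wind(\alpha,A)\,\alpha\pmod\Z\qquad\text{if $(\alpha,A)$ is UH.}
\end{equation}

\subsection{Schr\"odinger cocycles}
For a suitable lift, $\varrho(\alpha,S^v_E)=1-N_{v,\alpha}(E)$. For rational $\alpha$ this holds phase by phase. For irrational $\alpha$, the spectrum is the support of $dN_{v,\alpha}$, and $E\notin\Sigma_{v,\alpha}$ if and only if $(\alpha,S_E^v)$ is UH \cite{Jo}.

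\section{Single-harmonic cocycles}\label{sec:model}

For $\lambda>0$, let $\cP_\lambda$ be the set of maps $P:\T\to\SL(2,\R)$, homotopic to a constant, such that
\[
P=\widehat P_{-1}z^{-1}+\widehat P_0+\widehat P_1z,\qquad|\tr\widehat P_1|=\lambda .
\]
We call $P$ and $\pm C^{-1}P(\cdot+x_0)C$ \emph{equivalent} if $C\in\SL(2,\R)$ and $x_0\in\T$. Equivalence preserves $\cP_\lambda$, $L$, uniform hyperbolicity and the winding number.

Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form on $2\times2$ matrices with $\langle M,M\rangle=\det M$. On real matrices it has signature $(2,2)$, and $\langle I,M\rangle=\frac12\tr M$. From $\det P\equiv1$ we get
\begin{equation}\label{eq:orth}
\det\widehat P_{\pm1}=0,\qquad\langle\widehat P_0,\widehat P_{\pm1}\rangle=0 .
\end{equation}

\subsection{The model family}
Let $R(\theta)$ be the rotation by the angle $\theta$, and put
\[
Z(\phi)=\begin{pmatrix}\cos\phi&\sin\phi\\ \sin\phi&-\cos\phi\end{pmatrix},\qquad D_t(\phi)=\cosh t\,I+\sinh t\,Z(\phi).
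\]
Then $Z(\phi)Z(0)=R(\phi)$ and
\begin{equation}\label{eq:rule}
D_t(\phi)R(\theta)=R(\theta)D_t(\phi-2\theta).
\end{equation}
The cocycles $U^\pm_{t,s,\theta}(x)=R(\theta)D_t(\pm2\pi x)D_s(0)$ satisfy
\begin{equation}\label{eq:trU}
\tr U^\pm_{t,s,\theta}(x)=2\cosh t\cosh s\cos\theta+2\sinh t\sinh s\cos(\theta\pm2\pi x).
\end{equation}
For $s,t>0$ they belong to $\cP_\lambda$ with $\lambda=\sinh t\sinh s$.

We need coordinates in which the two signs meet along the AMO. For $|\e|<1$ and $E\in\R$, put $b=2\lambda/(1-\e^2)$ and
\begin{gather*}
\xi_\e=\begin{pmatrix}0&1\\-\e^2&0\end{pmatrix},\qquad
\Theta_\e(x)=\sqrt{1+\e^2b^2}\,I+b\begin{pmatrix}\e\sin2\pi x&-\cos2\pi x\\-\e^2\cos2\pi x&-\e\sin2\pi x\end{pmatrix},\\
P_{\e,E}(x)=P^\lambda_{\e,E}(x)=e^{E\xi_\e}\,\Theta_\e(x)\,R(\pi/2).
\end{gather*}
Then $P_{0,E}=S_E^{2\lambda\cos}$. Note that $|\tr e^{E\xi_\e}|\le2$, and that $P_{\e,E+\pi/\e}=-P_{\e,E}$ for $\e\ne0$.

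For $\e\ne0$, define $s,t>0$ by
\begin{equation}\label{eq:st}
e^{-s}=|\e|,\qquad\sinh t=|\e|b,\qquad\text{so that}\quad\sinh s\sinh t=\lambda .
\end{equation}
Let $\pm=\sgn\e$ and $\Lambda=\diag(|\e|^{-1/2},|\e|^{1/2})$. Conjugation by $\Lambda$ sends the three factors of $P_{\e,E}$ to $R(-|\e|E)$, $D_t(\pm2\pi x-\pi/2)$ and $R(\pi/2)D_s(0)$. By \eqref{eq:rule},
\begin{equation}\label{eq:PU}
\Lambda^{-1}P_{\e,E}(x)\Lambda=U^\pm_{t,s,\pi/2-|\e|E}(x\pm\tfrac14).
\end{equation}
In particular $P_{\e,E}\in\cP_\lambda$.

\begin{lemma}\label{lem:class}
There is a continuous function $\e:\cP_\lambda\to(-1,1)$ with $\e(P_{\e_0,E})=\e_0$, such that every $P\in\cP_\lambda$ is equivalent to $P_{\e(P),E}$ for some $E$ with $|\e(P)E|\le\pi/2$. Moreover $\det\widehat P_0\ge1$.
\end{lemma}

\begin{proof}
Write $P=\widehat P_0+Q_1\cos2\pi x+Q_2\sin2\pi x$. Since $\det P\equiv1$, the three coefficients are pairwise orthogonal, and there is $\kappa\in\R$ with
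\[
\det Q_1=\det Q_2=-\kappa,\qquad\det\widehat P_0=1+\kappa .
\]
Suppose $\kappa<0$. Then $\det\widehat P_0\le0$ by the signature, so scaling $\widehat P_0$ down to $0$ keeps the determinant at least $1$. The resulting loop is $Q_1(\cos2\pi x\,I+\sin2\pi x\,Q_1^{-1}Q_2)$, with $(Q_1^{-1}Q_2)^2=-I$. This loop is not contractible, a contradiction. Hence $\kappa\ge0$, and
\[
P=\bigl(\sqrt{1+\kappa}\,I+Z_1\cos2\pi x+Z_2\sin2\pi x\bigr)C_0,
\]
where $C_0\in\SL(2,\R)$, $\tr Z_i=0$, $Z_i^2=\kappa I$ and $Z_1Z_2=-Z_2Z_1$.

\emph{Case $\kappa>0$.} After a constant conjugation, $Z_1=\sqrt\kappa\,Z(0)$ and $Z_2=\pm\sqrt\kappa\,Z(\pi/2)$. The sign is the sense of rotation of the elliptic matrix $Z_2Z_1$, so it is locally constant and invariant under equivalence. The first factor of $P$ is now $D_t(\pm2\pi x)$ with $\sinh t=\sqrt\kappa$. Write $C_0=R(\theta)D_s(\phi)$ with $s\ge0$. By \eqref{eq:rule}, conjugation by $R(\phi/2)$ and a translation turn $P$ into $U^\pm_{t,s,\theta}$. Then \eqref{eq:trU} gives $\sinh s\sinh t=\lambda$, and we conclude by \eqref{eq:PU} and periodicity in $E$.

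\emph{Case $\kappa=0$.} Now $Z_1,Z_2$ are orthogonal null vectors in the Lorentzian space of real traceless matrices, so they are proportional. After a translation and a conjugation, $Z_2=0$ and $Z_1=\nu e_1e_2^\top$, with $|\nu\,(C_0)_{21}|=2\lambda$. A change of sign and an upper triangular conjugation give $C_0=\begin{psmallmatrix}E&-1\\1&0\end{psmallmatrix}$ and $\nu=\pm2\lambda$. Translating by $1/2$ if necessary, we reach $P_{0,E}$.

In both cases $\e=\e(P)$ is determined by $2\lambda\e/(1-\e^2)=\pm\sqrt\kappa$, and so it is continuous.
\end{proof}

\subsection{Shifting the label}
With $s,t$ as in \eqref{eq:st}, define
\[
\sigma(\e)=\sgn(\e)\,\frac t{s+t},\qquad\sigma(0)=0 .
\]
This is an increasing homeomorphism of $(-1,1)$. For $\e\in(0,1)$ put $\e^*=-e^{-t}$. The map $\e\mapsto\e^*$ is a bijection onto $(-1,0)$ which exchanges $s$ and $t$. Hence
\begin{equation}\label{eq:sigma}
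\sigma(\e^*)=\sigma(\e)-1 .
\end{equation}

\begin{lemma}\label{lem:shift}
Let $\alpha\in\R$ and $\e\in(0,1)$. There is a bijection $E\mapsto E^*$ of $\R$ such that $(\alpha,P_{\e,E})$ is conjugate, by an entire conjugacy of degree one, to a cocycle equivalent to $P_{\e^*,E^*}$.
\end{lemma}

\begin{proof}
Let $B(x)=R(\pi x)D_s(-2\pi x)^{-1}$, which has degree one. By \eqref{eq:rule},
\[
B(x+\alpha)^{-1}U^+_{t,s,\theta}(x)B(x)=D_s(-2\pi(x+\alpha))\,R(\theta-\pi\alpha)\,D_t(0)=U^-_{s,t,\theta-\pi\alpha}(x+\theta/\pi).
\]
Now apply \eqref{eq:PU} on both sides.
\end{proof}

\subsection{The height of a cocycle}
Let $P\in\cP_\lambda$.

Suppose first that $\alpha\notin\Q$. As $\Im x\to+\infty$, $zP$ tends to the rank one matrix $\widehat P_{-1}$, whose nonzero eigenvalue has modulus $\lambda$. So $L_y-2\pi y\to\log\lambda$, and Theorem~\ref{thm:avila} gives
\begin{equation}\label{eq:Ly}
L_y(\alpha,P)=\max\{L(\alpha,P),\ \log\lambda+2\pi|y|\}.
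\end{equation}
Thus $L\ge\log^+\lambda$, with strict inequality exactly when $(\alpha,P)$ is UH.

Suppose next that $\alpha=p/q$. The trace of the $q$-th iterate $P_q$ is a $1/q$-periodic trigonometric polynomial of degree $q$. Its top coefficient is $\pm(\tr\widehat P_1)^q$, by \eqref{eq:orth}. This gives the Chambers formula
\begin{equation}\label{eq:chambers}
\tr P_q(x)=a(P)+2\lambda^q\cos(2\pi qx+\varphi).
\end{equation}
The cocycle is UH exactly when $|a(P)|>2+2\lambda^q$. In that case
\[
L=\frac1q\int_\T\operatorname{arccosh}\Bigl(\frac{|a(P)|}2+\lambda^q\cos2\pi x\Bigr)dx .
\]

We define the \emph{height} by
\[
\hh(\alpha,P)=\begin{cases}L(\alpha,P)-\log^+\lambda,&\alpha\notin\Q,\\[3pt]
\dfrac{|a(P)|}{2+2\lambda^q}-1,&\alpha=p/q.\end{cases}
\]
For fixed $\alpha$ and $\lambda$, it has the following properties:
\begin{itemize}
\item it is upper semicontinuous, and invariant under equivalence and conjugation;
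\item it is positive exactly on the UH set;
\item on the UH set, $L$ is a strictly increasing function of $\hh$.
\end{itemize}

\begin{lemma}\label{lem:large}
Let $\lambda_0\ge1$ and $\e_1<1$. There is $E_*$ with the following property. If $\lambda\in[\lambda_0^{-1},\lambda_0]$, $|\e|\le\e_1$, $|E|\ge E_*$ and $|\e E|\le\pi/2$, then for every $\alpha$ the cocycle $(\alpha,P_{\e,E})$ is UH, with
\[
\wind=0,\qquad L\ge\log(|E|/2),\qquad\hh\ge1 .
\]
\end{lemma}

\begin{proof}
Let $w=\sin(\e E)/\e$, with $w=E$ if $\e=0$. Then $|w|\ge2|E|/\pi$ and $|\e w|\le1$. We have $e^{E\xi_\e}=w\,e_1e_2^\top+O(1)$ and $e_2^\top\Theta_\e R(\pi/2)=e_1^\top+O(\e)$. Therefore
\[
P_{\e,E}=w\,e_1e_1^\top+O(1).
\]
For $E_*$ large, the cone $\{|v_2|\le|v_1|\}$ is mapped strictly into itself, and $|v_1|$ is multiplied by at least $|E|/2$. At frequency $p/q$ this gives $|a(P_{\e,E})|\ge(|E|/2)^q$. So $\hh\ge1$ at every frequency, once $E_*\ge16\lambda_0$.
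\end{proof}

If $|\sigma(\e)|\le1/2$, then $\sinh s\ge\sqrt\lambda$. For $\lambda$ in a compact subset of $(0,\infty)$, this implies $|\e|\le\e_1$ with a uniform $\e_1<1$, so Lemma~\ref{lem:large} applies.

\section{Monotonicity of gap heights}\label{sec:mono}

In this section $\lambda>0$ and $\alpha\in\R$ are fixed. The frequency may be rational.

\subsection{A maximum principle}

\begin{proposition}\label{prop:max}
If $P\in\cP_\lambda$ and $(\alpha,P)$ is UH, then $P$ is not a local maximum of $L(\alpha,\cdot)$ on $\cP_\lambda$.
\end{proposition}

\begin{proof}
Let $\Pi^u,\Pi^s$ be the projections associated with the splitting, and put $X=\Pi^u-\Pi^s$. This is a real analytic traceless matrix function with
\begin{equation}\label{eq:inv}
X(x+\alpha)P(x)=P(x)X(x).
\end{equation}
Along a smooth curve of cocycles through $P$ with velocity $\dot P$, the derivative of $L$ is
\begin{equation}\label{eq:dL}
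\frac12\int_\T\tr(XP^{-1}\dot P)\,dx .
\end{equation}
Indeed, in a frame that diagonalizes $P$, the unstable multiplier has relative first variation $\tr(\Pi^uP^{-1}\dot P)$, and $\tr(P^{-1}\dot P)=0$.

Assume that $P$ is a local maximum.

\medskip
\noindent\textbf{Step I: Lagrange multipliers.}
On the space of real matrix trigonometric polynomials of degree at most one, consider the map $\Psi(P)=(\det P,\tr\widehat P_1)$. Its first component is a real trigonometric polynomial of degree at most two, and its second is a complex number. Near $P$, the level set of $\Psi$ through $P$ lies in $\cP_\lambda$. For a real matrix function $Y$, consider the condition
\begin{equation}\label{eq:bal}
\widehat Y_0=0,\qquad\widehat Y_1=\gamma I,\qquad\widehat Y_{-1}=\bar\gamma I .
\end{equation}

We first check that $\Psi$ is a submersion at $P$. A functional that annihilates the range of $D\Psi(P)$ amounts to a real trigonometric polynomial $f$ of degree at most two and a number $\gamma\in\C$, such that $Y=fP^{-1}$ satisfies \eqref{eq:bal}. Taking adjugates, we obtain
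\[
\widehat f_1\widehat P_{-1}+\widehat f_0\widehat P_0+\widehat f_{-1}\widehat P_1=0,\qquad
\widehat f_2\widehat P_{-1}+\widehat f_1\widehat P_0+\widehat f_0\widehat P_1=\gamma I .
\]
Recall \eqref{eq:orth}, $\det\widehat P_0\ge1$ and $\tr\widehat P_{-1}\ne0$. Pairing the first identity with $\widehat P_0$ gives $\widehat f_0=0$. Pairing the second with $\widehat P_{-1}$ gives $\gamma=0$, and pairing it with $\widehat P_0$ gives $\widehat f_1=0$. Then $\widehat f_2=0$ as well, so the functional vanishes.

Hence \eqref{eq:dL} vanishes on $\ker D\Psi(P)$. It follows that there are $f$ and $\gamma$ such that
\[
Y=(X-fI)P^{-1}
\]
satisfies \eqref{eq:bal}.

\medskip
\noindent\textbf{Step II: A second invariant section.}
By \eqref{eq:inv},
\[
YP=X-fI,\qquad PY=X(\cdot+\alpha)-fI .
\]
Let the subscript $+$ denote the part of a Fourier series with modes $j\ge1$. By \eqref{eq:bal}, $Y-Y_+$ is the sum of $\bar\gamma z^{-1}I$ and modes $j\le-2$. So its products with $P$ have no positive modes. The products of $Y_+$ with $P$ have no negative modes, and their constant term is $\gamma\widehat P_{-1}$. Therefore $W=X_++\gamma\widehat P_{-1}$ satisfies
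\[
W=f_+I+Y_+P,\qquad W(\cdot+\alpha)=f_+I+PY_+ .
\]
It follows that $W(x+\alpha)P(x)=P(x)W(x)$. After subtracting a constant multiple of $I$, we have a traceless solution
\[
W=X_++C
\]
of \eqref{eq:inv}, with $C$ constant.

With respect to $E^u\oplus E^s$, the off-diagonal entries of a solution of \eqref{eq:inv} grow exponentially in one direction of time unless they vanish. As $W$ is bounded, $W=gX$ for a continuous scalar function $g$ with $g(x+\alpha)=g(x)$.

\medskip
\noindent\textbf{Step III: The contradiction.}
If $\alpha\notin\Q$, then $g$ is constant. If $g\ne1$, comparing positive modes gives $X_+=0$. If $g=1$, comparing negative modes shows that $X$ has none. Since $X$ is real, it is constant in either case. So $P$ is diagonal in a fixed real basis. Its two diagonal entries are real trigonometric polynomials with product $1$, hence constants. This contradicts $\tr\widehat P_1\ne0$.

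If $\alpha=p/q$, let $T=P_q-\frac12(\tr P_q)I$. On the unit circle $X=\chi T$, where
\[
\chi=\pm2\bigl((\tr P_q)^2-4\bigr)^{-1/2}
\]
has constant sign. By \eqref{eq:chambers} and $|a(P)|>2+2\lambda^q$, the function $\det T=1-\frac14(\tr P_q)^2$ has only simple zeros in $\C\setminus\{0\}$. It has poles at $0$ and $\infty$. So $T$ vanishes nowhere in $\C\setminus\{0\}$, and has poles at $0$ and $\infty$.

Now $W=g\chi T$ on the circle, and $W$ is holomorphic on the closed unit disc. Hence $g\chi$ extends holomorphically to the disc and vanishes at $0$. Likewise $X-W=(1-g)\chi T$ is holomorphic outside the disc, including at $\infty$. Hence $(1-g)\chi$ extends there and vanishes at $\infty$. Both functions have mean zero on the circle. So does their sum $\chi$, which is impossible.
\end{proof}

\begin{remark}
Passing from an invariant section $X$ to $X_+$ is the usual way of generating isospectral flows of Toda type. Step II says that this flow is trivial at a critical point of $L$.
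\end{remark}

\subsection{The chain of gaps}
For $d\in\Z$ and $|\e|<1$, let $\Phi_d(\e)$ be the supremum of $\hh(\alpha,P_{\e,E})$ over all $E$ for which $(\alpha,P_{\e,E})$ is UH with winding number $d$. Put $\Phi_d(\e)=0$ if there is no such $E$. Lemma~\ref{lem:shift} gives $\Phi_d(\e)=\Phi_{d-1}(\e^*)$ for $\e>0$. In view of \eqref{eq:sigma}, the formula
\[
\Phi\bigl(d-\sigma(\e)\bigr)=\Phi_d(\e)
\]
defines a function $\Phi=\Phi^{\alpha,\lambda}$ on $\R$.

For an integer $d\ne0$, $\Phi(d)$ is the height of the gap of the AMO with winding number $d$. We have $P_{0,-E}(x+\frac12)=-Z(0)P_{0,E}(x)Z(0)$, and $Z(0)$ reverses orientation. Therefore
\begin{equation}\label{eq:sym}
\Phi(-d)=\Phi(d),\qquad d\in\Z .
\end{equation}

\begin{theorem}\label{thm:mono}
The function $\Phi$ is finite on $\R\setminus\{0\}$ and tends to $0$ at infinity. It is nonincreasing on $(0,\infty)$ and nondecreasing on $(-\infty,0)$, strictly so where it is positive.
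\end{theorem}

\begin{proof}
\emph{Semicontinuity.} Let $\tau_0=d-\sigma(\e_0)\ne0$. For $\e$ near $\e_0$, the supremum defining $\Phi_d(\e)$ can be restricted to a fixed compact set of energies. This follows from periodicity in $E$ if $\e_0\ne0$, and from periodicity and Lemma~\ref{lem:large} if $d\ne0$.

For $\delta>0$, the set $\{\hh\ge\delta\}$ is closed and consists of UH cocycles, so the winding number is locally constant on it. Consequently $\Phi$ is finite and upper semicontinuous at $\tau_0$, and the supremum is attained if it is positive.

\emph{Decay.} The set of $(\e,E)$ with $|\sigma(\e)|\le1/2$, $|E|\le E_*$ and $\hh\ge\delta$ is compact. So only finitely many winding numbers occur on it. Every $\tau$ can be written as $d-\sigma(\e)$ with $|\sigma(\e)|\le1/2$. Hence $\Phi(\tau)\le\delta$ for large $|\tau|$.

\emph{No positive local maximum.} Suppose that $\Phi$ has a local maximum at $\tau_0=d-\sigma(\e_0)\ne0$, with $\Phi(\tau_0)>0$. Let it be attained by $P=P_{\e_0,E_0}$. Every $P'\in\cP_\lambda$ near $P$ is UH with winding number $d$. By Lemma~\ref{lem:class}, $P'$ is equivalent to some $P_{\e,E}$ with $\e$ near $\e_0$. Thus
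\[
\hh(\alpha,P')\le\Phi(d-\sigma(\e))\le\Phi(\tau_0)=\hh(\alpha,P).
\]
So $L(\alpha,P')\le L(\alpha,P)$, contrary to Proposition~\ref{prop:max}.

\emph{Conclusion.} Suppose that $0<\tau_1<\tau_2$, $\Phi(\tau_2)\ge\Phi(\tau_1)$ and $\Phi(\tau_2)>0$. By semicontinuity and decay, the maximum of $\Phi$ on $[\tau_1,\infty)$ is attained at some $\tau_0>\tau_1$. This is a positive local maximum, which we have just excluded. The negative half-line is treated in the same way.
\end{proof}

\begin{corollary}\label{cor:select}
Let $\lambda\in[\lambda_0^{-1},\lambda_0]$, $|\sigma(\e)|\le1/2$ and $d\in\Z$, and suppose $\Phi(|d|+1)>0$. Then there is $E$ with $|E|\le E_*=E_*(\lambda_0)$ such that $(\alpha,P_{\e,E})$ is UH with winding number $d$, and
\[
\hh(\alpha,P_{\e,E})\ge\min\{1,\Phi(|d|+1)\}.
\]
\end{corollary}

\begin{proof}
If $d=0$ and $|\e|E_*\le\pi/2$, take $E=E_*$ and use Lemma~\ref{lem:large}.

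Otherwise $\tau=d-\sigma(\e)$ satisfies $0<|\tau|\le|d|+1$. By Theorem~\ref{thm:mono} and \eqref{eq:sym}, $\Phi(\tau)\ge\Phi(|d|+1)$. Let $E$ attain $\Phi(\tau)$, with $|\e E|\le\pi/2$. Then $|E|\le E_*$. For $d\ne0$ this follows from Lemma~\ref{lem:large}, and for $d=0$ from $|\e|E_*>\pi/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heights}]
Let $\alpha\notin\Q$. The spectrum of the AMO is a Cantor set \cite{AJ}, so it has infinitely many gaps. By \eqref{eq:rho}, the gap with label $k$ has winding number $-k$. By \eqref{eq:sym}, it follows that $\Phi(d)>0$ for arbitrarily large $d$. Theorem~\ref{thm:mono} then gives
\begin{equation}\label{eq:pos}
\Phi(d)>0\quad\text{for every integer }d\ge1\qquad(\alpha\notin\Q).
\end{equation}
So every label occurs, and $\eta_k=\log^+\lambda+\Phi(|k|)$. The remaining claims are contained in Theorem~\ref{thm:mono}.
\end{proof}

\section{Gap estimates at rational frequencies}\label{sec:rat}

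\subsection{A lower bound for the height}
By monotonicity, it is enough to find one gap of the AMO that has a large label and is not too small. We do this by showing that the AMO is quantitatively far from a finite-gap operator. We work in the chiral gauge, for which see \cite{JK}. Gaussian binomial coefficients also underlie the gap estimate of \cite{CEY}.

\begin{proposition}\label{prop:rat}
For every $\lambda_0\ge1$ there is $c_0>0$ such that, for $\lambda\in[\lambda_0^{-1},\lambda_0]$ and every integer $1\le M<q/2$,
\[
\Phi^{p/q,\lambda}(M)\ge q^{-1}(c_0M/q)^{2M}.
\]
\end{proposition}

\begin{proof}
Put $\zeta=e^{2\pi ip/q}$, $\Delta(E)=a(P_{0,E})$ and $R_0=3+2\lambda$. By \eqref{eq:chambers}, $\Delta$ is the Floquet discriminant of the periodic AMO at a suitable phase. It is monic of degree $q$, with all roots in $[-2-2\lambda,2+2\lambda]$.

\medskip
\noindent\textbf{Step I: A Jacobi matrix with spectrum $\{|\Delta|\le2+2\lambda^q\}$.}
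Let $U_0$ be the cyclic shift on $\C^q$ and let $V_0=\diag(\zeta^n)$. Put $U=e^{i\theta_1}U_0$, $V=e^{i\theta_2}V_0$ and
\[
\mathcal H=U+U^*+\lambda(V+V^*).
\]
This is the Bloch matrix of the AMO. So the mean of $\det(E-\mathcal H)$ over $(\theta_1,\theta_2)$ is $\Delta(E)$.

The pair $(U_0,U_0^{-1}V_0)$ obeys the same commutation relation as $(U_0,V_0)$. It is therefore unitarily equivalent to $(U_0,e^{i\theta_0}V_0)$ for some $\theta_0$. Hence $\mathcal H$ is unitarily equivalent to
\[
e^{i\theta_1}U_0(1+\lambda zV_0)+\text{its adjoint},\qquad z=e^{i(\theta_0+\theta_2-\theta_1)}.
\]
This is a cyclic Jacobi matrix with zero diagonal. Its off-diagonal entries have moduli $a_n(z)$, where
\[
a_n(z)^2=1+\lambda^2+\lambda(z\zeta^n+z^{-1}\zeta^{-n}).
\]
Averaging the determinant over $\theta_1$, with $z$ fixed, removes the two full cycles. What remains is
\[
\mathcal D(E,z)=\sum_{\mathfrak m}(-1)^{|\mathfrak m|}E^{q-2|\mathfrak m|}\prod_{n\in\mathfrak m}a_n(z)^2,
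\]
where $\mathfrak m$ runs over the subsets of $\Z/q\Z$ with no two adjacent elements. As a Laurent polynomial in $z$, it has degree at most $q/2$ and is invariant under $z\mapsto\zeta z$. So it does not depend on $z$, and $\mathcal D=\Delta$.

Let $\Omega=\{z:(-z)^q=-1\}$. For $z\in\Omega$ we have $\prod_na_n(z)=1+\lambda^q$. The periodic Jacobi operator on $\ell^2(\Z)$ with coefficients $a_n(z)$ then has discriminant $\Delta/(1+\lambda^q)$. Its spectrum is $\{|\Delta|\le2+2\lambda^q\}$. Let $G_1,\dots,G_{q-1}$ be the closed, possibly degenerate, gaps of this set.

Let $Q(E,z)$ be the characteristic polynomial of the $(q-1)\times(q-1)$ truncation with off-diagonal entries $a_1,\dots,a_{q-2}$. By Floquet theory \cite[Chapter~7]{Te},
\[
Q(E,z)=\prod_{l=1}^{q-1}(E-\nu_l(z)),\qquad\nu_l(z)\in G_l\qquad(z\in\Omega).
\]

\medskip
\noindent\textbf{Step II: A gap with a large label.}
If $G_l$ is nondegenerate, the cocycle $(p/q,P_{0,E})$ is UH in its interior. By \eqref{eq:rho}, the winding number $d$ there satisfies $dp\equiv-l\pmod q$. Let $\mathcal B$ be the set of those $l$ for which $G_l$ is nondegenerate and $|d|<M$. Then $n_0=|\mathcal B|\le2M-2$. Let $\delta$ be the largest length of a gap $G_l$ with $l\notin\mathcal B$. We claim that
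\begin{equation}\label{eq:delta}
\delta\ge\frac1{2q}\Bigl(\frac{\lambda M}{4eR_0^2\,q}\Bigr)^M .
\end{equation}
We may assume $q\delta\le1$. Choose $E_l\in G_l$ for $l\notin\mathcal B$, and expand at $E=\infty$:
\[
f(E,z)=\frac{Q(E,z)}{\prod_{l\notin\mathcal B}(E-E_l)}=\sum_{j\ge0}f_j(z)E^{n_0-j}.
\]

Let $z\in\Omega$ and $|E|=R_0$. For $l\notin\mathcal B$, the quotient $(E-\nu_l)/(E-E_l)$ is within $\delta$ of $1$. So $f$ differs from the polynomial $\prod_{l\in\mathcal B}(E-\nu_l)$ by at most $2q\delta(2R_0)^{n_0}$. Since $2M>n_0$, Cauchy's formula gives
\begin{equation}\label{eq:upper}
|f_{2M}(z)|\le2q\delta\,(2R_0)^{2M},\qquad z\in\Omega .
\end{equation}

On the other hand, $Q=\sum_j(-1)^je_j(z)E^{q-1-2j}$. Here $e_j$ is the sum of $\prod_{n\in\mathfrak m}a_n^2$ over the $j$-element sets $\mathfrak m\subset\{1,\dots,q-2\}$ with no two adjacent elements. Thus $f_{2M}$ is a Laurent polynomial of degree at most $M$. Up to sign, its coefficient of $z^M$ equals that of $e_M$, which is
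\[
\lambda^M\sum_{|\mathfrak m|=M}\zeta^{\sum_{n\in\mathfrak m}n}=\lambda^M\zeta^{M^2}\prod_{j=1}^M\frac{1-\zeta^{q-M-j}}{1-\zeta^j}.
\]
The numerators involve $M$ distinct $q$-th roots of unity, all different from $1$. The $j$-th smallest numerator therefore has modulus at least $2j/q$. The denominators have modulus at most $2$. So the coefficient has modulus at least
\[
\lambda^MM!/q^M\ge(\lambda M/eq)^M .
\]
Since $2M<q$, this coefficient is also the average of $z^{-M}f_{2M}(z)$ over $\Omega$. Comparison with \eqref{eq:upper} proves \eqref{eq:delta}.

\medskip
\noindent\textbf{Step III: From length to height.}
We have found a gap of length $\delta$ whose winding number satisfies $|d|\ge M$. On this gap $(\log|\Delta|)''\le-q/(4R_0^2)$, and $|\Delta|=2+2\lambda^q$ at both ends. At its midpoint, therefore, $\hh\ge q\delta^2/(32R_0^2)$. Finally, $\Phi(M)\ge\Phi(|d|)$ by Theorem~\ref{thm:mono}, and $\Phi(|d|)=\Phi(d)$ by \eqref{eq:sym}.
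\end{proof}

\subsection{Persistence under exponentially small perturbations}

\begin{lemma}\label{lem:robust}
Let $p_n/q_n\to\alpha\notin\Q$, and let $Q^{(n)}\in\cP_{\lambda_n}$ converge to $Q\in\cP_\lambda$. Suppose that $\hh(p_n/q_n,Q^{(n)})\ge e^{-o(q_n)}$, and let $c>0$. Then for large $n$, every cocycle $(\alpha',A')$ with
\[
|\alpha'-p_n/q_n|+|A'-Q^{(n)}|_0\le e^{-cq_n}
\]
is UH, with the same winding number as $(p_n/q_n,Q^{(n)})$.
\end{lemma}

\begin{proof}
If $(\alpha,Q)$ is UH, this follows from (F1). Otherwise $L(\alpha,Q)=\ell:=\log^+\lambda$. Write $q=q_n$, and let $T$ be the $q$-th iterate of $(p_n/q_n,Q^{(n)})$.

By (F2), the $j$-th iterates of all the cocycles in question are bounded by $e^{j\ell+o(q)}$ for $j\le q$. Telescoping gives
\[
|T|_0+|\partial_xT|_0\le e^{q\ell+o(q)},\qquad|A'_q-T|_0\le e^{q\ell-cq+o(q)} .
\]
By \eqref{eq:chambers}, $|\tr T|\ge2+(2+2\lambda_n^q)\hh\ge2+e^{q\ell-o(q)}$. So the eigenvalues $\mu^{\pm1}$ of $T(x)$, with $|\mu|>1$, satisfy
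\[
|\mu|-|\mu|^{-1}=\sqrt{(\tr T)^2-4}\ge e^{q\ell-o(q)} .
\]
The spectral projections $\Pi^u,\Pi^s$ of $T$ are $\frac12I\pm\bigl(T-\frac12(\tr T)I\bigr)/(\mu-\mu^{-1})$. They and their $x$-derivatives are thus bounded by $e^{o(q)}$.

The point $x'=x+q\alpha'$ is within $qe^{-cq}$ of $x$ in $\T$. Hence
\[
\|\Pi^\ast(x')A'_q(x)-\Pi^\ast(x)T(x)\|\le e^{q\ell-cq+o(q)},\qquad\ast\in\{u,s\}.
\]
Suppose $\|\Pi^s(x)v\|\le\|\Pi^u(x)v\|=1$, so that $\|v\|\le2$. For large $n$,
\[
\|\Pi^u(x')A_q'(x)v\|-\|\Pi^s(x')A'_q(x)v\|\ge|\mu|-|\mu|^{-1}-e^{q\ell-cq+o(q)}>0 .
\]
So $A'_q$ maps the cone field $\{\|\Pi^sv\|\le\|\Pi^uv\|\}$ strictly into itself, and $(\alpha',A')$ is UH. Both unstable directions lie in this cone field, so they have the same degree.
\end{proof}

\section{Global normal form for Type I cocycles}\label{sec:nf}

Fix $y_0>4r>0$. Call $(\alpha,A)$ \emph{admissible} if $\alpha\notin\Q$, $A$ is holomorphic near $\{|\Im x|\le y_0+4r\}$, and for some $\lambda>0$
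\begin{equation}\label{eq:adm}
L_y(\alpha,A)=\log\lambda+2\pi y\qquad\text{for }|y-y_0|\le4r .
\end{equation}
Every Type I cocycle is admissible for suitable $y_0$ and $r$. By evenness and convexity,
\begin{equation}\label{eq:sandwich}
\log^+\lambda\le L(\alpha,A)\le\log\lambda+2\pi(y_0-4r).
\end{equation}
Small divisors enter only through the quantity
\[
K(\alpha)=1+\sum_{j\ge1}\frac{e^{-2\pi rj}}{\|j\alpha\|}\in[1,\infty].
\]

\begin{proposition}\label{prop:nf}
Let $(\alpha,A)$ be admissible, and let $\alpha_n\to\alpha$ with $K_n=K(\alpha_n)<\infty$. Along a subsequence, there are analytic conjugacies $B_n$ and parameters $\lambda_n\to\lambda$, $\e_n$, $E_n$, $x_n$, with $|\sigma(\e_n)|\le1/2$, such that
\begin{equation}\label{eq:nf}
B_n(x+\alpha_n)^{-1}A(x)B_n(x)=\pm P^{\lambda_n}_{\e_n,E_n}(x+x_n).
\end{equation}
Moreover, for a constant $C$ independent of $n$,
\begin{equation}\label{eq:nfbound}
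\|B_n\|_{y_0+r}\le e^{CK_n},\qquad|\deg B_n|\le CK_n .
\end{equation}
\end{proposition}

If $\beta(\alpha)=0$, then $K(\alpha)<\infty$. So Theorem~\ref{thm:nf} is the case $\alpha_n=\alpha$ of Proposition~\ref{prop:nf}.

\subsection{Main ingredients}
Put $\mathcal S=\{|\Im x-y_0|<2r\}$ and $\mathcal A=\{|\Im x|<y_0+2r\}$. We regard both as annuli in the variable $z$.

\begin{lemma}\label{lem:frame}
Let $(\alpha,A)$ be admissible. There is $C$ with the following property. Suppose that $K=K(\alpha')<\infty$ and that $|\alpha'-\alpha|+\|A'-A\|_{y_0+4r}$ is small enough. Then there is a holomorphic map $F:\mathcal S\to\SL(2,\C)$, bounded by $e^{CK}$, such that
\begin{equation}\label{eq:diag}
F(x+\alpha')^{-1}A'(x)F(x)=\diag(c/z,\,z/c).
\end{equation}
Here $|c/z|>1$ on $\mathcal S$, and $|c|\to\lambda$ as $(\alpha',A')\to(\alpha,A)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:avila} and \eqref{eq:sandwich}, $(\alpha,A)$ is UH on every line with $|y-y_0|<4r$. Holomorphic line bundles on an annulus are trivial, so $E^u$ and $E^s$ have nonvanishing holomorphic sections there.

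Project these sections onto the splitting of $(\alpha',A')$ and normalize the determinant. By (F1), on $|y-y_0|\le3r$ we obtain a uniformly bounded frame $F_0$ which conjugates $A'$ to $\diag(m,1/m)$. The multiplier $m$ is close to that of $(\alpha,A)$.

For $(\alpha,A)$ itself, $\int\log|m(x+iy)|\,dx=\log\lambda+2\pi y$, so $m$ has winding number $-1$. The same is true nearby. Hence $m=cz^{-1}e^{\mu}$, where $\mu$ is uniformly bounded, $\widehat\mu_0=0$ and $|c|$ is close to $\lambda$.

On $\mathcal S$ we have $|\widehat\mu_jz^j|\le Ce^{-2\pi r|j|}$. So the function
\[
\psi=\sum_{j\ne0}\frac{\widehat\mu_jz^j}{e^{2\pi ij\alpha'}-1}
\]
is bounded by $CK$ on $\mathcal S$. Take $F=F_0\diag(e^\psi,e^{-\psi})$.
\end{proof}

The next lemma says that a real holomorphic vector cannot stay very close to $E^u$ or to $E^s$. Put $y_1=y_0+r$.

\begin{lemma}\label{lem:obs}
In the setting of Lemma~\ref{lem:frame}, let $w$ be a $\C^2$-valued holomorphic function on $|\Im x|<y_0+2r$ that is real on $\R$ and satisfies $w(x+1)=\pm w(x)$. Write $F^{-1}w=(w^u,w^s)^\top$. Then for all integers $l\ge0$,
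\[
|w^s|_{y_0}\le e^{CK}\bigl(e^{Cl}|w^u|_{y_1}+e^{-2\pi rl}|w^s|_{y_1}\bigr).
\]
The same holds with $u$ and $s$ exchanged. In particular, if $w^u\equiv0$ or $w^s\equiv0$, then $w\equiv0$.
\end{lemma}

\begin{proof}
The function $A'_lw$ is real on $\R$, so $|A'_lw|_{y_1}=|A'_lw|_{-y_1}$. The maximum principle gives $|A'_lw|_{y_0}\le|A'_lw|_{y_1}$. Put $\Lambda_y=|c|e^{2\pi y}$. By \eqref{eq:diag}, this inequality implies
\[
\Lambda_{y_0}^{-l}|w^s|_{y_0}\le e^{CK}\bigl(\Lambda_{y_1}^l|w^u|_{y_1}+\Lambda_{y_1}^{-l}|w^s|_{y_1}\bigr).
\]
Since $\Lambda_{y_0}/\Lambda_{y_1}=e^{-2\pi r}$, the claim follows. For the other inequality use $A'_{-l}$. For the last assertion let $l\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:nf}}
For large $n$, let $F$ and $c$ be given by Lemma~\ref{lem:frame} for $(\alpha_n,A)$. Put $\lambda_n=|c|$, $\zeta=e^{2\pi i\alpha_n}$, $K=K_n$ and $z^{1/2}=e^{\pi ix}$.

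\medskip
\noindent\textbf{Step I: Gluing.}
The disc $\mathbb D=\{|z|<e^{-2\pi(y_0-2r)}\}$ meets $\mathcal A$ in $\mathcal S$. Put $w^\sharp(x)=\overline{w(\bar x)}$. Let $\Gamma$ be the space of holomorphic maps $w:\mathcal A\to\C^2$ such that both $F^{-1}w$ and $F^{-1}w^\sharp$ extend holomorphically to $\mathbb D$.

This is the space of sections of a rank two bundle on the Riemann sphere, with transition functions $F$ and $F^\sharp$. Its determinant is trivial. By the Birkhoff--Grothendieck theorem \cite{Gr} it is $\mathcal O(j)\oplus\mathcal O(-j)$ for some $j$, so $\dim\Gamma\ge2$. Since $\Gamma$ is stable under $\sharp$, it contains two independent elements $w_1,w_2$ that are real on $\R$. The function $\det(w_1,w_2)$ is holomorphic on the sphere, so it is a real constant.

We claim that there are a conjugacy $B$, holomorphic on $|\Im x|<y_0+2r$, and $\nu\in\{0,1\}$ such that
\begin{equation}\label{eq:G}
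G=\diag(z^{\nu/2},z^{-\nu/2})F^{-1}B\quad\text{extends holomorphically to }\mathbb D .
\end{equation}
If $\det(w_1,w_2)\ne0$, rescale $w_2$ and take $B=(w_1,w_2)$ and $\nu=0$.

If $\det(w_1,w_2)=0$, some nontrivial real combination $w_0$ of $w_1$ and $w_2$ vanishes at $x=0$. Then $w=w_0/\sin\pi x$ is holomorphic, real and antiperiodic. Moreover $F^{-1}w=z^{1/2}(f_1,f_2)^\top$, with $f_1,f_2$ holomorphic on $\mathbb D$. Put
\[
B(x)=\bigl(w(x),\ A(x-\alpha_n)w(x-\alpha_n)\bigr).
\]
By \eqref{eq:diag}, property \eqref{eq:G} holds with $\nu=1$. So $\det B$ extends to the sphere and is a real constant. If this constant were zero, then
\[
\frac cz\,f_1(z)f_2(\zeta z)=\frac zc\,f_1(\zeta z)f_2(z).
\]
Comparing orders of vanishing at $z=0$ would give $f_1\equiv0$ or $f_2\equiv0$. This contradicts Lemma~\ref{lem:obs}. Rescaling one column of $B$ proves the claim.

Let $P=B(\cdot+\alpha_n)^{-1}AB$. It is holomorphic on $\mathcal A$, and on $\mathcal S$ it equals
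\[
G(\zeta z)^{-1}\diag(c'/z,\,z/c')\,G(z),\qquad c'=ce^{\pi i\nu\alpha_n}.
\]
Since $\det G=1$, $P$ extends to $\mathbb D$ with a simple pole at $0$, and its residue has trace $c'$. By reality, it extends to the opposite disc with a simple pole at $\infty$. Hence $P\in\cP_{\lambda_n}$.

Lemma~\ref{lem:class} puts $P$ in the form \eqref{eq:nf}. If $|\sigma(\e_n)|>1/2$, we apply Lemma~\ref{lem:shift} or its inverse, and use \eqref{eq:sigma}. We thus obtain \eqref{eq:nf} with $|\sigma(\e_n)|\le1/2$ and $|\e_nE_n|\le\pi/2$. Denote its right-hand side by $P^{(n)}$.

\medskip
\noindent\textbf{Step II: Compactness.}
We have $L(\alpha_n,P^{(n)})=L(\alpha_n,A)\le\log|A|_0$. By Lemma~\ref{lem:large}, the $E_n$ are bounded. Along a subsequence, therefore, $P^{(n)}\to P^{(\infty)}\in\cP_\lambda$.

We check that $L(\alpha,P^{(\infty)})\le L(\alpha,A)$. If $(\alpha,P^{(\infty)})$ is not UH, its exponent is $\log^+\lambda$, and we use \eqref{eq:sandwich}. If it is UH, then by (F1) and (F2),
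\[
L(\alpha,P^{(\infty)})=\lim_{n\to\infty}L(\alpha_n,A)\le L(\alpha,A).
\]
Now \eqref{eq:Ly} and \eqref{eq:sandwich} show that $(\alpha,P^{(\infty)})$ is admissible. For large $n$, Lemma~\ref{lem:frame} then provides a frame $F'$ for $(\alpha_n,P^{(n)})$, bounded by $e^{CK}$.

\medskip
\noindent\textbf{Step III: The size of the conjugacy.}
A conjugacy preserves $E^u$ and $E^s$, so on $\mathcal S$
\begin{equation}\label{eq:Bdiag}
B_n=F\diag(g,1/g)\,F'^{-1}.
\end{equation}
By \eqref{eq:diag}, the ratio $g(x+\alpha_n)/g(x)$ is constant. Also $g(x+1)=\pm g(x)$. As $\alpha_n$ is irrational, $g=\kappa e^{\pi ijx}$ for some $\kappa\ne0$ and $j\in\Z$.

For $l\in\Z$, we may replace $B_n$ by $(A_lB_n)(\cdot-l\alpha_n)$, and translate $P^{(n)}$ and $F'$ by $-l\alpha_n$. This preserves \eqref{eq:nf}, with a new $x_n$, and changes $j$ to $j-2l$. So we may assume $j\in\{0,1\}$.

Suppose $|\kappa|\le1$. Each row of $F'^{-1}$ has norm between $e^{-CK}$ and $e^{CK}$. By \eqref{eq:Bdiag}, some column $w$ of $B_n$ satisfies
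\[
|w^s|_{y_0}\ge e^{-CK}|\kappa|^{-1},\qquad|w^s|_{y_1}\le e^{CK}|\kappa|^{-1},\qquad|w^u|_{y_1}\le e^{CK}|\kappa| .
\]
Lemma~\ref{lem:obs} gives
\[
1\le e^{CK}\bigl(e^{Cl}|\kappa|^2+e^{-2\pi rl}\bigr)\qquad\text{for all }l\ge0 .
\]
Take the least $l$ with $e^{CK-2\pi rl}\le1/2$. Then $l=O(K)$, and so $|\kappa|\ge e^{-C'K}$. If $|\kappa|\ge1$, exchanging $u$ and $s$ gives $|\kappa|\le e^{C'K}$.

Thus $|B_n|_{y_1}\le e^{CK}$, with a new constant $C$. Reality and the maximum principle give the first bound in \eqref{eq:nfbound}.

\medskip
\noindent\textbf{Step IV: The degree.}
The function $\varphi=((B_n)_{11}+i(B_n)_{21})^2$ is $1$-periodic and holomorphic, and its winding number on $\R$ is $\deg B_n$. It is bounded by $e^{CK}$ on $|\Im x|\le y_0$. On $\R$ it has modulus at least $e^{-CK}$, because $\det B_n=1$.

The function $y\mapsto\int\log|\varphi(x+iy)|\,dx$ is convex, with derivative $-2\pi\deg B_n$ at $y=0$. Evaluating it at $\pm y_0$ gives $2\pi y_0|\deg B_n|\le2CK$. This completes the proof. \qed

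\section{Proof of the main theorems}\label{sec:proof}

\subsection{A locking criterion}

\begin{lemma}\label{lem:lock}
Let $\alpha\notin\Q$ and $\varrho(\alpha,A)\equiv k\alpha\pmod\Z$. Let $C(x)=B(x)C_0B(x)^{-1}$, where $B$ is a conjugacy and $C_0\in\SL(2,\R)$ satisfies $|\tr C_0|\le2$. If $(\alpha,CA)$ is UH with winding number $k$, then $A$ is a local maximum or a local minimum of $\varrho(\alpha,\cdot)$.
\end{lemma}

\begin{proof}
Fix a lift $\widetilde A$. By \eqref{eq:rho}, we can choose the lift $\widetilde C$ so that $\varrho(\widetilde C\widetilde A)=\varrho(\widetilde A)$. It has the form $\widetilde B_x\widetilde C_0\widetilde B_x^{-1}$ for some lift $\widetilde C_0$ of $C_0$.

The function $\widetilde C_0(\theta)-\theta$ does not change sign. Otherwise $C_0$ would fix two directions without being $\pm I$, and so would be hyperbolic. Hence either $\widetilde C_x\ge\mathrm{id}$ for all $x$, or $\widetilde C_x\le\mathrm{id}$ for all $x$.

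By (F1) and \eqref{eq:rho}, the rotation number is constant near $CA$. In the first case, for all $A'$ near $A$,
\[
\varrho(\widetilde A')\le\varrho(\widetilde C\widetilde A')=\varrho(\widetilde C\widetilde A)=\varrho(\widetilde A).
\]
In the second case the inequality is reversed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cocycle}}
Let $\varrho(\alpha,A)\equiv k\alpha\pmod\Z$, and choose $y_0$ and $r$ so that $(\alpha,A)$ is admissible. We construct a matrix function $C$ as in Lemma~\ref{lem:lock}.

\medskip
\noindent\textbf{Case 1: $K(\alpha)<\infty$.}
Proposition~\ref{prop:nf}, with $\alpha_n=\alpha$, gives
\[
B(x+\alpha)^{-1}A(x)B(x)=\pm P_{\e,E}(x+x_0),\qquad|\sigma(\e)|\le1/2 .
\]
By \eqref{eq:pos} and Corollary~\ref{cor:select}, there is $E'$ such that $(\alpha,P_{\e,E'})$ is UH with winding number $k-\deg B$. Put
\[
C(x)=B(x+\alpha)\,e^{(E'-E)\xi_\e}\,B(x+\alpha)^{-1}.
\]
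Then $B$ conjugates $(\alpha,CA)$ to $\pm P_{\e,E'}(\cdot+x_0)$. So $(\alpha,CA)$ is UH with winding number $k$, and Lemma~\ref{lem:lock} applies.

\medskip
\noindent\textbf{Case 2: $K(\alpha)=\infty$.}
Now $\|j\alpha\|\le e^{-\pi rj}$ for infinitely many $j$. So there are fractions $p_n/q_n$ with $q_n\to\infty$ and $|\alpha-p_n/q_n|\le e^{-\pi rq_n}$. Put
\[
N_n=\lceil e^{\pi rq_n}\rceil,\qquad\alpha_n=\frac{p_n}{q_n}+\frac{\sqrt2}{N_n}.
\]
We claim that
\begin{equation}\label{eq:Kn}
K_n=K(\alpha_n)=o(q_n).
\end{equation}
Since $\|m\sqrt2\|\ge1/(4m)$ for all $m\ge1$,
\[
\|j\alpha_n\|\ge\frac{\|jq_nN_n\alpha_n\|}{q_nN_n}=\frac{\|jq_n\sqrt2\|}{q_nN_n}\ge\frac1{4jq_n^2N_n}.
\]
The terms of $K_n$ with $j\ge q_n$ therefore contribute $O(q_n^3e^{-\pi rq_n})$. For $j<q_n$ and large $n$, we have $q_n\|j\alpha_n\|\ge1/2$. For each fixed $j$, we have $q_n\|j\alpha_n\|\to\infty$. So \eqref{eq:Kn} follows by dominated convergence.

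Apply Proposition~\ref{prop:nf} to the sequence $\alpha_n$, and put $d_n=k-\deg B_n$. By \eqref{eq:nfbound} and \eqref{eq:Kn}, $M_n=|d_n|+1=o(q_n)$. Proposition~\ref{prop:rat} gives
\[
\Phi^{p_n/q_n,\lambda_n}(M_n)\ge q_n^{-1}(c_0M_n/q_n)^{2M_n}=e^{-o(q_n)} .
\]
Next apply Corollary~\ref{cor:select} at the frequency $p_n/q_n$. It yields $|E_n'|\le E_*$ such that
\[
Q^{(n)}=\pm P^{\lambda_n}_{\e_n,E_n'}(\cdot+x_n),
\]
with the same sign as in \eqref{eq:nf}, is UH at that frequency, with winding number $d_n$ and height at least $e^{-o(q_n)}$. Along a subsequence, $Q^{(n)}$ converges to an element of $\cP_\lambda$.

Put
\[
C_n(x)=B_n(x+\alpha_n)\,e^{(E_n'-E_n)\xi_{\e_n}}\,B_n(x+\alpha_n)^{-1}.
\]
By \eqref{eq:nf}, at the original frequency $\alpha$ the map $B_n$ conjugates $C_nA$ to
\[
A'(x)=B_n(x+\alpha)^{-1}B_n(x+\alpha_n)\,Q^{(n)}(x).
\]
Cauchy's estimate, \eqref{eq:nfbound} and \eqref{eq:Kn} give
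\[
|A'-Q^{(n)}|_0\le e^{o(q_n)}|\alpha-\alpha_n|\le e^{-\pi rq_n+o(q_n)} .
\]
By Lemma~\ref{lem:robust} with $c=\pi r/2$, the cocycle $(\alpha,A')$ is UH with winding number $d_n$ for large $n$. Hence $(\alpha,C_nA)$ is UH with winding number $d_n+\deg B_n=k$. Lemma~\ref{lem:lock} finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Apply Theorem~\ref{thm:cocycle} to $A=S^v_{E_0}$. Since $\varrho=1-N_{v,\alpha}$, the function $N_{v,\alpha}$ has a local maximum or a local minimum at $E_0$. Being nondecreasing, it is constant on an open interval with endpoint $E_0$. That interval is disjoint from $\Sigma_{v,\alpha}$, so $E_0$ is an endpoint of a gap.

Now let the operator be of Type I and let $k\ne0$. The continuous function $N_{v,\alpha}$ takes the value $\{k\alpha\}\in(0,1)$ at some spectral energy. The gap just found next to that energy has label $k$. \qed

\subsection{Proof of Theorem \ref{thm:amo}}
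Choose a nondegenerate compact interval $Y\subset(\frac1{2\pi}\log^+(1/\lambda),h)$. If $E$ lies in the spectrum of the AMO, then $L(E)=\log^+\lambda$. By \eqref{eq:Ly}, $L_y(E)=\log\lambda+2\pi y>0$ for $y$ near $Y$. By Theorem~\ref{thm:avila}, the cocycle is UH on these lines, and its unstable multiplier has winding number $-1$.

By (F1) and compactness, both properties persist for $y\in Y$, for all $E$ in a fixed neighborhood of that spectrum, and for all $f$ with $\|f\|_h$ small. So $L_y$ still has slope $2\pi$ on $Y$. For small $f$ this neighborhood contains $\Sigma_{2\lambda\cos+f,\alpha}$. The perturbed operator is therefore of Type I, and Theorem~\ref{thm:main} applies. \qed

\end{document}
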